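\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\Harmonic}{\textsc{Harmonic}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{A Near-Optimal Deterministic $k$-Server Algorithm\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The work function algorithm attains the optimal deterministic competitive ratio $k$ for the online $k$-server problem, but it is not known to run in polynomial time. The randomized \Harmonic{} algorithm is fast and was recently shown to be $2k^4$-competitive (Huang, 2026), but its ratio is at least $k(k+1)/2$. We give a deterministic algorithm that is $O(k\log^6k\log n)$-competitive on every $n$-point metric and serves each request in polynomial time, however many requests came before. This is within a polylogarithmic factor of the lower bound $k$. The main ingredient is an online rounding theorem for arbitrary metrics. It turns a fractional algorithm into a deterministic one in polynomial time and loses a factor $O(k\log^4k)$, which is optimal up to logarithms of $k$.
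\end{abstract}

\section{Introduction}\label{sec:intro}
An instance of the $k$-server problem~\cite{MMS90} consists of a metric space $(V,d)$, starting points for $k$ servers, and requests $r_1,r_2,\ldots\in V$ that are revealed one at a time. Some server has to reach each request before the next one is revealed. An algorithm is $\alpha$-competitive if the distance its servers travel is at most $\alpha$ times the offline optimum, up to an additive constant.

When computation is free, the problem is understood. No deterministic algorithm has ratio below $k$~\cite{MMS90}, and the work function algorithm (WFA) has ratio exactly $k$~\cite{CKZ26}. Randomization does not help against an adaptive online adversary~\cite{RS94}. Against an oblivious adversary, a recent preprint obtains ratio $O(\log^2k)$~\cite{OAI26}.

Much less is known when each request must be served in polynomial time. WFA either maintains a table with $\binom nk$ entries, where $n=|V|$, or solves a flow problem that grows with the request sequence~\cite{RS22,CC26}. Coester and Cosson~\cite{CC26} gave a polynomial-time randomized algorithm with ratio $O(\log^2k\log n)$, but only against oblivious adversaries. Against adaptive online adversaries, Huang~\cite{Hua26} recently proved that the memoryless \Harmonic{} algorithm is $2k^4$-competitive. No sharper analysis can bring \Harmonic{} close to the optimal ratio, since it has a lower bound of $k(k+1)/2$~\cite{RS94}. Among deterministic algorithms, running Double Coverage~\cite{CL91} on a minimum spanning tree is efficient, but guarantees only $k(n-1)$.

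This leaves open whether the power of WFA depends on its computational cost. We show that, up to a polylogarithmic factor, it does not.

\begin{theorem}\label{thm:main}
There is a deterministic $k$-server algorithm that is $O(k\log^6k\log n)$-competitive on every $n$-point metric. For integer distances at most $\Delta$, its preprocessing time, memory, and time per request are polynomial in $n$ and $\log\Delta$.
\end{theorem}

We know of no earlier polynomial-time algorithm with ratio $k\cdot\polylog n$ on all metrics, even a randomized one against adaptive online adversaries. The ratio is $k^{1+o(1)}$ whenever $\log n=k^{o(1)}$. Unlike \Harmonic, our algorithm uses memory, and its ratio and running time depend on $n$.

Theorem~\ref{thm:main} follows from a rounding theorem whose loss does not depend on the metric. An \emph{$m$-guide} is a deterministic online algorithm that controls $mk$ particles of mass $1/m$ and brings at least $m$ of them to every request. It pays mass times distance. The average of $m$ deterministic $k$-server algorithms is an $m$-guide, and so is any fractional algorithm whose masses are multiples of $1/m$.

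\begin{theorem}\label{thm:round}
On every $n$-point metric of diameter $\Delta$, every $m$-guide can be converted online into a deterministic $k$-server algorithm with the following guarantee. If the guide pays $T$, the algorithm pays
\[
 O(k\log^4k)\cdot T+O(k\Delta).
\]
For integer distances, the conversion takes time $\poly(n,m,\log\Delta)$ per request.
\end{theorem}

A loss of $\Omega(k/\log k)$ is unavoidable. On $k+1$ uniformly spaced points, the marking algorithm~\cite{FKLMSY91} yields an $O(\log k)$-competitive guide, while deterministic algorithms have ratio at least $k$.

The rounding arranges the guide's mass in a binary tree and gives each node a \emph{demand}, slightly above its mass. Every node must hold at least the integer part of its demand in servers. The total inflation has to stay below one server. We spend it on a margin at every internal node, so that the guide must move a noticeable amount of mass to send a server back and forth between the two children. A node gets a margin proportional to its diameter divided by the gap between its children. If these ratios sum to $\widetilde O(k)$, the rounding loses $\widetilde O(k)$.

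No fixed tree has this property on a general metric, so the tree has to follow the guide. We use the guide's cost as a clock and rebuild the part of the tree at distance scale $\ell$ whenever the clock advances by $\ell$. Two issues arise. First, rebuilding can move mass $k$ times faster than the guide does, so this movement must not be multiplied by the rounding loss. We pay for it only once, through a matching argument. Second, every scale is rebuilt at the same amortized rate, and the number of scales is not bounded in terms of $k$. We show that their total weight is nevertheless $\widetilde O(k)$. This bound holds locally, which lets a large-scale node set aside margins for descendants that have not been built yet.

\paragraph{Organization.} Section~\ref{sec:prelim} constructs an efficient guide from known results. Section~\ref{sec:warmup} treats a fixed tree. Section~\ref{sec:tree} defines the moving tree and proves its properties, and Section~\ref{sec:analysis} completes the algorithm and its analysis. The appendices contain a counting lemma and the running-time details.

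\subsection{Related Work}
Ben-David et al.~\cite{BBKTW94} derandomize algorithms that are competitive against adaptive adversaries. Their method is not efficient in general and can square the ratio. WFA can discard its history from time to time~\cite{Col12}. However, paying for a restart requires the optimum to move a distance comparable to the diameter, which can take $\Omega(\Delta)$ requests. The implementation in~\cite{OAI26U} of the $O(\log^2k)$-competitive algorithm concerns oblivious adversaries, and its running time depends on the length of the request counter. For metrics that are effective resistances, the memoryless algorithm of~\cite{CDRS93} is $k$-competitive.

Fractional algorithms can be rounded to \emph{randomized} ones with constant loss on hierarchically separated trees~\cite{BBMN15}. The work closest to ours is~\cite{CC26}, which discretizes the fractional algorithms of~\cite{BCLLM18,BGMN19} on such trees using hysteresis. We use its main theorem as a black box. Our margins are also a form of hysteresis, but our output is a single configuration and our tree changes over time.

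Several other ingredients have precedents. Inflating the target mass by a factor $1+\Theta(1/k)$ is suggested by the analysis in~\cite{Hua26}. Superadditive functions of subtree masses are used for rounding in~\cite{BCLLM18}. The radii and the greedy selection in Section~\ref{sec:sites} are adapted from Mettu and Plaxton~\cite{MP03}. Touring a spanning tree and summing normalized lengths over all scales goes back to the traversal algorithm of Borodin, Linial, and Saks~\cite{BLS92}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $2\le k\le n$ and distances are integers. We allow an algorithm to move several servers in one step; postponing moves until they are needed never increases the cost. Constants hidden in $O(\cdot)$ are absolute. For a guide, $y_t(p)$ is the position of particle $p$ after step $t$, and
\[
 T_t=\frac1m\sum_{u=1}^t\sum_p d\bigl(y_{u-1}(p),y_u(p)\bigr)
\]
is its cost so far. We write $T$ for its final cost.

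\paragraph{An Efficient Guide.}
A $10$-HST is the metric on the leaves of a rooted tree in which all leaves have the same depth and edge lengths shrink by a factor $10$ at each level. We use two known results.

\begin{fact}[{\cite[Theorem~1]{CC26}}]\label{fact:cc}
On $10$-HSTs with $n$ leaves and diameter $\Delta$, there is an $O(\log^2k)$-competitive randomized $k$-server algorithm that serves each request in time $\poly(n,\log\Delta)$ and uses $O(\log k)$ random bits in total.
\end{fact}

\begin{fact}[\cite{CCGGP98,FRT04}]\label{fact:frt}
Given an $n$-point metric $(V,d)$, one can compute deterministically, in polynomial time, a distribution on $\poly(n)$ many $10$-HSTs $d'$ with leaf set $V$ such that $d'\ge d$ always and $\mathbb E[d'(u,v)]\le O(\log n)\,d(u,v)$ for all $u,v$.
\end{fact}

The second result is usually stated with shrinking factor $2$; changing this factor to $10$ costs a constant in the distortion.

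\begin{lemma}[Efficient Guide]\label{lem:guide}
There is a polynomial-time $m$-guide with $m=\poly(n)$ whose cost is at most $O(\log^2k\log n)\cdot\OPT$ plus a constant independent of the requests.
\end{lemma}
\begin{proof}
Suppose Fact~\ref{fact:frt} gives $M$ trees with probabilities $\pi_1,\ldots,\pi_M$. List tree $i$ exactly $\lfloor2M\pi_i\rfloor$ times. The list has at least $M$ entries, so tree $i$ makes up at most a $2\pi_i$ fraction of it. On each listed tree, run the algorithm of Fact~\ref{fact:cc} with each of its $\poly(k)$ random strings. The guide is the average of all these deterministic algorithms. Each pays at most as much in $d$ as in its tree, and the average optimum over the listed trees is $O(\log n)\cdot\OPT$.
\end{proof}

\paragraph{The Clock.}
Our algorithm will keep a server on every point that holds $m$ particles. It can therefore ignore steps in which the guide does not move, and we assume $T_t>T_{t-1}$ for all $t\ge1$.

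For $i\in\mathbb Z$, let $\ell_i=4^i$. Let $j(t)$ be the largest $j$ such that $(T_{t-1},T_t]$ contains a multiple of $\ell_j$, and let $j(0)=\infty$. Time $t$ \emph{refreshes} all levels $i\le j(t)$. A \emph{level-$i$ phase} starts at a time that refreshes level $i$ and ends just before the next such time. Each level-$i$ phase lies inside a level-$(i+1)$ phase. Put
\[
 \theta_t=64\,\ell_{j(t)}.
\]
If a level-$i$ phase starts at $s$ and contains a later time $t$, then
\begin{equation}\label{eq:phase}
 T_t-T_s<\ell_i,\qquad \theta_s\ge64\ell_i,\qquad \theta_t\le16\ell_i.
\end{equation}

\section{Warmup: Rounding on a Fixed Tree}\label{sec:warmup}
Consider a rooted binary tree whose leaves are points of $V$, and identify each node with the set of leaves below it. We call it a \emph{demand tree} if it carries the following data. Every node $A$ has a demand $\dem(A)\ge0$, and the demand of the root is less than $k+1$. Every internal node $Q$, with children $A$ and $A'$, has a length $L(Q)\ge\diam(Q)$ and a margin $\gamma_Q\in(0,1]$ such that
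\begin{equation}\label{eq:margin}
 \dem(Q)\ge\dem(A)+\dem(A')+\gamma_Q.
\end{equation}

Suppose all $k$ servers are on leaves, and let $x(A)$ be the number in $A$. The \emph{slack} of $A$ is $\sigma(A)=x(A)+1-\dem(A)$. A node is \emph{violated} if its slack is at most $0$, that is, if $x(A)<\lfloor\dem(A)\rfloor$. The root is never violated. A configuration is \emph{feasible} if no node is violated. In that case every leaf of demand at least $1$ holds a server.

\paragraph{A Potential That Pays for Repairs.}
We penalize a node once its slack drops below half of its parent's margin. Let
\[
 \psi_\gamma(\sigma)=\begin{cases}1-\sigma&\text{if }\sigma\le0,\\ \max\{0,\,1-2\sigma/\gamma\}&\text{if }\sigma\ge0,\end{cases}
 \qquad
 \Phi=\sum_{Q}2L(Q)\sum_{A\text{ child of }Q}\psi_{\gamma_Q}\bigl(\sigma(A)\bigr).
\]
The function $\psi_\gamma$ is nonnegative, nonincreasing, and $(2/\gamma)$-Lipschitz.

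\begin{lemma}[Repair]\label{lem:repair}
In a demand tree, any configuration can be made feasible in polynomial time, at a cost no larger than the resulting decrease of $\Phi$.
\end{lemma}
\begin{proof}
By~\eqref{eq:margin}, the children of any internal node $Q$ satisfy
\begin{equation}\label{eq:slack}
 \sigma(A)+\sigma(A')\ge\sigma(Q)+1+\gamma_Q.
\end{equation}
Choose a violated node $A$ whose parent $Q$ is not violated. Its sibling has $\sigma(A')>1+\gamma_Q$. Descend from $A'$ as follows. At an internal node $Q'$ of slack at least $1$, inequality~\eqref{eq:slack} provides a child of slack at least $1+\gamma_{Q'}/2$; continue to that child. We reach a leaf of slack greater than $1$, which therefore holds a server. Move this server to any leaf of $A$, at cost at most $L(Q)$.

Only the nodes on the descent lose slack. Each keeps at least half of its parent's margin, so its penalty stays zero. The slack of $A$ rises by $1$ from a nonpositive value, which lowers its penalty by at least $1-\gamma_Q/2\ge1/2$. Thus $\Phi$ drops by at least $L(Q)$. Each such move lowers the integer $\sum_A\max\{0,\lfloor\dem(A)\rfloor-x(A)\}$, so polynomially many moves suffice.
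\end{proof}

\paragraph{An Example.}
Take a cycle of $2k$ points with unit spacing, and build a balanced binary tree over the points in cyclic order. Set $L(Q)=|Q|$ and $\gamma_Q=\eps L(Q)$. Let $\dem(A)$ be the guide's mass in $A$ plus the margins of all internal nodes contained in $A$. The lengths sum to $O(k\log k)$, so we may take $1/\eps=O(k\log k)$. When the guide moves mass $\eta$ between adjacent points, $O(\log k)$ demands increase, and each raises $\Phi$ by at most $4\eta/\eps$. Lemma~\ref{lem:repair} then gives a rounding with loss $O(k\log^2k)$.

This tree cuts a short edge at its top level, so it distorts distances by a factor of order $k$. The distortion is harmless because long nodes receive proportionally large margins. What matters is that there are only $O(k)$ points and that the lengths, measured in units of the gap, have a small sum. We now recover these features on a general metric.

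\section{The Moving Tree and Its Motivation}\label{sec:tree}
At every time $t$ we construct a demand tree $\T_t$ from the guide's trajectory alone. Section~\ref{sec:sites} collects the guide's mass on at most $3k$ \emph{sites}, which will be the leaves. Section~\ref{sec:clusters} groups the sites into clusters that stay fixed during each phase. Section~\ref{sec:demands} refines the clusters into a binary tree and sets the demands.

\subsection{Sites and Anchors}\label{sec:sites}
The guide may scatter small amounts of mass over many points. To measure this, let the \emph{radius} $\rho_t(v)$ be the average distance from $v$ to its $m$ nearest particles at time $t$. For $s\le t$,
\begin{equation}\label{eq:lip}
 |\rho_t(u)-\rho_t(v)|\le d(u,v),\qquad |\rho_t(v)-\rho_s(v)|\le T_t-T_s.
\end{equation}
By Markov's inequality, particles of total mass at least $1/2$ lie within distance $2\rho_t(v)$ of $v$. Also, $\rho_t(v)=0$ exactly when $v$ holds at least $m$ particles.

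We maintain a set $S_t$ of sites and, for each particle $p$, an \emph{anchor} $z_t(p)\in S_t$. A point $v$ is \emph{active} at time $t$ if $\rho_t(v)\le\theta_t$. Starting from $S_{-1}=\emptyset$, we perform the following at each time $t\ge0$.
\begin{enumerate}
\item \emph{Select.} Scan the active points in order of nondecreasing radius. Select $v$ unless a point selected earlier in the scan lies within distance $12\rho_t(v)$ of it.
\item \emph{Retire.} Retire a site $f\in S_{t-1}$ if it is active or if a selected point lies within distance $8\rho_t(f)$ of it. In either case there is a selected point $f'$ with
\[
 d(f,f')\le12\rho_t(f),\qquad\rho_t(f')\le\rho_t(f).
\]
Fix one as the \emph{successor} of $f$. The set $S_t$ consists of the selected points and the sites that were not retired. Every selected point counts as \emph{born} at time $t$, even if it was a site before.
\item \emph{Reassign.} A particle at position $y$ is \emph{reassigned} if $\rho_t(y)\le3\theta_t$ and $d(y,S_t)\le12\rho_t(y)$. Its anchor then becomes a site nearest to $y$. Any other particle keeps its anchor, or passes to the successor if that anchor was retired.
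\end{enumerate}
Every particle at an active point is reassigned; at time $0$, this is every particle. Let $\nu_t(A)$ be the mass of the particles anchored in $A$. We call it the mass of $A$.

\begin{lemma}[Sites]\label{lem:sites}
The following hold at every time $t$.
\begin{enumerate}[label=(\alph*)]
\item A site $f$ retired at time $t$ has $\rho_t(f)\le9\theta_t$.
\item Every site has mass at least $1/3$. In particular, $|S_t|\le3k$.
\item Every point holding at least $m$ particles is a site of mass at least $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be born at time $s$, with radius $R=\rho_s(f)\le\theta_s$. We begin with two observations. First,
\begin{equation}\label{eq:fresh}
 T_t-T_s\le R/15\qquad\text{if $f$ is inactive at all times in $(s,t]$.}
\end{equation}
Indeed, suppose $\delta=T_t-T_s>0$ and choose $j$ with $\ell_j\le\delta<4\ell_j$. Some time $u\in(s,t]$ refreshes level $j$, so $R+\delta\ge\rho_u(f)>\theta_u>16\delta$. Second,
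\begin{equation}\label{eq:central}
 \rho_s(v)\ge R/4\qquad\text{if }d(v,f)\le9R.
\end{equation}
Otherwise $v$ is active at time $s$, and a selected point of radius less than $R$ lies within distance $3R$ of $v$. That point would have prevented the selection of $f$.

(a) The claim is clear if $f$ is active at time $t$. Otherwise~\eqref{eq:fresh} applies and gives $\rho_t(f)\le16R/15$. Some point $v$ selected at time $t$ has $d(v,f)\le8\rho_t(f)\le9R$. Hence $R/4\le\rho_s(v)\le\theta_t+R/15$. This gives $R\le8\theta_t$ and $\rho_t(f)\le9\theta_t$.

(b) While $f$ survives, every other site $g$ has $d(f,g)>6R$. If $g$ was born at time $s$, the selection rule gives $d(f,g)>12R$. If $g$ was born earlier, it was not retired at time $s$, so $d(f,g)>8\rho_s(g)>8R$. If $g$ was born at a later time $u$, then $f$ was not retired at that time, so $d(f,g)>8\rho_u(f)\ge8\cdot\frac{14}{15}R$. Thus $f$ is the unique nearest site of every point within distance $3R$ of it.

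Consider a particle whose position $y$ at time $s$ is within distance $2R$ of $f$. We have $\rho_s(y)\le3R\le3\theta_s$, and $d(y,f)\le8\rho_s(y)$ by~\eqref{eq:central}. So the particle is reassigned to $f$. It remains anchored there as long as $f$ survives and the particle has traveled at most $R$. These particles have mass at least $1/2$, and by~\eqref{eq:fresh}, those that travel farther have mass at most $1/15$. (If $R=0$, then~\eqref{eq:fresh} forces $t=s$.)

(c) A point of radius $0$ is selected, and all particles on it are reassigned to it.
\end{proof}

Sites may change even where the guide is not moving. However, a site of radius $R$ can change only about once while the clock advances by $R$. The next lemma turns this into a bound on speed that does not depend on the number of scales. It is proved in Appendix~\ref{app:count}.

\begin{lemma}[Counting Refreshes]\label{lem:count}
Let $1\le a\le b$, and let $R_a,\ldots,R_b\ge0$ have total variation $W$. Then
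\[
 \sum_{t\in[a,b]:\ R_t\le9\theta_t}R_t=O\Bigl(T_b-T_a+W+\max_tR_t\Bigr).
\]
\end{lemma}

\begin{lemma}[Successor Moves]\label{lem:succ}
Consider an object that occupies a site $f_t\in S_t$ at each time $t\in[a,b]$. In each step it may first move from a retired site to its successor, and may then make other moves. Suppose the other moves in step $t$ raise the radius $\rho_t$ of its location by at most $J_t\ge0$, and let $J=\sum_tJ_t$. Then its successor moves have total length $O(T_b-T_a+J+\rho^*)$, where $\rho^*$ is the radius of the site left by the first successor move, at the time of that move.
\end{lemma}
\begin{proof}
Let $R_t=\rho_t(f_{t-1})$, starting from the step of the first successor move. Successor moves do not raise the radius, so $R_{t+1}\le R_t+J_t+T_{t+1}-T_t$. Hence both the maximum and the total variation of this sequence are $O(T_b-T_a+J+\rho^*)$. A successor move in step $t$ has length at most $12R_t$, and $R_t\le9\theta_t$ by Lemma~\ref{lem:sites}(a). Apply Lemma~\ref{lem:count}.
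\end{proof}

\begin{lemma}[Anchor Movement]\label{lem:anchor}
$\displaystyle\frac1m\sum_p\sum_{t\ge1}d\bigl(z_{t-1}(p),z_t(p)\bigr)=O(kT+k\Delta)$.
\end{lemma}
\begin{proof}
Fix a particle $p$ that travels a total distance $\beta_p$, and let $R_t=\rho_t(y_t(p))$. By~\eqref{eq:lip}, this sequence has variation at most $T+\beta_p$. By Lemma~\ref{lem:count}, the sum of $R_t$ over the reassignments of $p$ is $O(T+\beta_p+\Delta)$. A reassignment at time $t$ gives an anchor of radius at most $13R_t$. So Lemma~\ref{lem:succ} bounds the anchor's successor moves by $O(T+\beta_p+\Delta)$ as well.

If $u<t$ are consecutive reassignment times, the anchor's jump at time $t$ is at most $12R_u+12R_t$, plus the successor moves and the particle's own travel between these times. Thus the anchor travels $O(T+\beta_p+\Delta)$ in total. Sum over the $mk$ particles and use $\sum_p\beta_p=mT$.
\end{proof}

The bound of Lemma~\ref{lem:anchor} already contains a factor $k$, so we cannot treat the anchors as a new guide and round them. We must separate the anchor moves caused by the guide from those caused by refreshing.

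\subsection{Clusters}\label{sec:clusters}
Let $D_i=768\ell_i$, and consider a level-$i$ phase starting at time $s$. Join two sites of $S_s$ if their distance is at most $5D_i$. The connected components are the \emph{level-$i$ clusters} of this phase.

A site $f$ born later in the phase has $\rho_s(f)\le17\ell_i$, by~\eqref{eq:phase} and~\eqref{eq:lip}. It was therefore active at time $s$ and lies within distance $D_i$ of $S_s$. We put it in the cluster of a nearest site of $S_s$. The triangle inequality gives
\begin{equation}\label{eq:gap}
 \text{sites present during the phase at distance at most $3D_i$ lie in the same level-$i$ cluster.}
\end{equation}
Here the two sites need not be present at the same time. Since $5D_i\le3D_{i+1}$, applying~\eqref{eq:gap} at level $i+1$ shows that each level-$i$ cluster lies inside one level-$(i+1)$ cluster, its \emph{parent}. At sufficiently low levels all clusters are single sites. At sufficiently high levels there is only one cluster.

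\begin{lemma}[Stability]\label{lem:stable}
There is a constant $c$ such that the following hold for every level-$i$ phase, with starting time $s$, and every time $t$ in it.
\begin{enumerate}[label=(\alph*)]
\item Successor moves in $(s,t]$ stay within a level-$i$ cluster.
\item If the anchor of $p$ changes its level-$i$ cluster at time $t>s$, then $p$ is reassigned at time $t$. Moreover, $p$ has traveled more than $8\ell_i$ since the later of $s$ and its previous reassignment.
\item Call a particle \emph{slow} if it travels at most $8\ell_i$ during $(s,t]$. The other particles have total mass less than $1/8$. The anchor of a slow particle stays in its level-$i$ cluster and satisfies $d(z_s(p),z_t(p))\le c\ell_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:sites}(a) and~\eqref{eq:phase}, such a move has length at most $12\cdot9\cdot16\ell_i\le3D_i$. Apply~\eqref{eq:gap}.

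(b) By (a), $p$ is reassigned at time $t$, so $\rho_t(y_t(p))\le48\ell_i$. Let $u$ be the later of $s$ and the previous reassignment, and suppose $p$ travels at most $8\ell_i$ during $(u,t]$. Then $\rho_u(y_u(p))\le57\ell_i$ by~\eqref{eq:lip}. In particular, if $u=s$, then $p$ is at an active point at time $s$. So in either case $p$ is reassigned at time $u$. At both times $u$ and $t$, the anchor is within distance $12\cdot57\ell_i\le D_i$ of the particle. Hence $d(z_u(p),z_t(p))\le3D_i$, and these two sites lie in the same cluster. Between $u$ and $t$ the anchor makes only successor moves, so it does not change cluster at time $t$.

(c) The mass bound follows from $T_t-T_s<\ell_i$, and slow particles keep their cluster by (b). Suppose a slow particle is reassigned during $(s,t]$, for the last time at $u$. The computation in (b), applied to the times $s$ and $u$, gives $d(z_s(p),z_u(p))\le3D_i$. If there is no such reassignment, put $u=s$. After time $u$ the anchor makes only successor moves. They have total length $O(\ell_i)$ by Lemma~\ref{lem:succ}, with $J=0$ and $\rho^*\le144\ell_i$.
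\end{proof}

In particular, every cluster has mass at least $1/3-1/8>1/5$ throughout its phase, so it always contains a current site.

\subsection{Local Trees and Demands}\label{sec:demands}
At the start $s$ of a level-$i$ phase, consider a level-$(i+1)$ cluster $P$ with $b\ge2$ children. Choose one site of $S_s$ from each child. Order the children by a preorder traversal of a minimum spanning tree of these representatives. The \emph{local tree} $\T_P$ is a balanced binary tree whose leaves are the children in this order. We say that it has level $i$, and we keep it for the duration of the phase. For each internal node $Q$, viewed as a union of children, define
\[
 L(Q)=\diam(Q\cap S_s)+2D_i,\qquad \omega(Q)=L(Q)/\ell_i.
\]
Then $L(Q)$ bounds the diameter of the sites in $Q$ throughout the phase. The \emph{weight} $\omega_P$ is the sum of $\omega(Q)$ over the internal nodes of $\T_P$. If $P$ has only one child, it has no local tree and $\omega_P=0$.

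Gluing the current local trees together, and identifying each cluster that has only one child with that child, gives a binary tree $\T_t$ with leaf set $S_t$. As in the warmup, the margin of $Q$ will be proportional to $\omega(Q)$. The following lemma says that enough mass is available everywhere to support these margins.

\begin{lemma}[Weight per Unit Mass]\label{lem:weight}
Fix a time $t$ and a site $f\in S_t$, and let $C_i$ be the level-$i$ cluster containing $f$. Then
\[
 \sum_i\frac{\omega_{C_i}}{\nu_t(C_i)}=O(\log^3k).
\]
\end{lemma}
\begin{proof}
Fix $i$ such that $P=C_{i+1}$ has $b\ge2$ children. Let $s$ and $s'\le s$ be the starts of the current phases at levels $i$ and $i+1$, and let $F=P\cap S_s$.

We first show that $F\cup\{f\}$ is connected by steps of length $O(\ell_i)$. The set $P\cap S_{s'}$ is connected by steps of length at most $5D_{i+1}$. Each of its sites has mass at least $1/3$ at time $s'$. So Lemma~\ref{lem:stable}(c), at level $i+1$, gives each of them a site of $F$ within distance $c\ell_{i+1}$. Conversely, each point of $F\cup\{f\}$ is within distance $D_{i+1}$ of $P\cap S_{s'}$. This proves the claim.

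Let $B$ be the ball of radius $(c+1)\ell_i$ around $f$, and let $a=|F\setminus B|$. Take a spanning tree of $F\cup\{f\}$ with edges of length $O(\ell_i)$, and contract the points in $B$ to $f$. Then attach the representatives that lie in $B$ directly to $f$. This connects all representatives with total length $O((a+b)\ell_i)$. The path that visits them in our chosen order therefore also has length $O((a+b)\ell_i)$. Similarly, a child $C$ with $a_C$ sites of $F$ outside $B$ has $\diam(C\cap S_s)=O((a_C+1)\ell_i)$.

The length $L(Q)$ is at most the length of the subpath on the representatives of $Q$, plus twice the largest diameter of a child in $Q$, plus $2D_i$. Nodes at the same depth of $\T_P$ are disjoint, and there are $O(\log k)$ depths. Hence
\begin{equation}\label{eq:weight}
 \omega_P=O\bigl((a+b)\log k\bigr).
\end{equation}

Next we find $\Omega(a+b)$ mass in $P$ that is far from $f$ in the hierarchy. The current sites of a level-$h$ cluster have diameter at most $(15k+2)D_h$. So there is an integer $q=O(\log k)$, independent of $i$, such that the current sites of $C_{i-q}$ are all within distance $\ell_i$ of $f$. By Lemma~\ref{lem:stable}(c) at level $i$, slow particles anchored in $F\setminus B$ at time $s$ are now anchored in $P\setminus C_{i-q}$. They have mass at least $a/3-1/8$. The $b-1$ children other than $C_i$ also lie outside $C_{i-q}$, and they have mass at least $(b-1)/5$. Thus $\nu_t(P)-\nu_t(C_{i-q})=\Omega(a+b)$. Together with~\eqref{eq:weight}, this gives
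\[
 \frac{\omega_{C_{i+1}}}{\nu_t(C_{i+1})}
 \le O(\log k)\left(1-\frac{\nu_t(C_{i-q})}{\nu_t(C_{i+1})}\right)
 \le O(\log k)\,\ln\frac{\nu_t(C_{i+1})}{\nu_t(C_{i-q})}.
\]
The masses $\nu_t(C_i)$ are nondecreasing in $i$ and lie in $[1/3,k]$. Summing over $i$, the logarithms telescope to at most $(q+1)\ln(3k)$.
\end{proof}

Fix an integer $H=O(\log^3k)$ such that the sum in Lemma~\ref{lem:weight} is always at most $H/4$. Multiplying by $\nu_t(f)$ and summing over sites shows that, at every time,
\begin{equation}\label{eq:total}
 \sum_P\omega_P\le kH/4.
\end{equation}
Set $\eps=1/(2kH)$ and $\gamma_Q=\eps\,\omega(Q)\le1/8$.

\paragraph{Reserving Margins in Advance.}
In the warmup, the demand of a node included the margins of its descendants. Now the descendants change much more often than the node itself. If its demand followed them, small-scale refreshes could trigger large-scale moves. Instead, we inflate the mass by a multiplier that starts at $1+\eps H$ and is used up on the way down.

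When $\T_P$ is built at time $s$, set $\xi_P=2\omega_P/\nu_s(P)$. Put $\xi_P=0$ if $P$ has one child. If $\T_P$ exists, then $\nu_s(P)\ge2/3$, and by Lemma~\ref{lem:stable}(c) the mass of $P$ stays within $1/8$ of this value while $\T_P$ is kept. So
\begin{equation}\label{eq:xi}
 \omega_P\le\xi_P\,\nu_t(P)\le4\omega_P.
\end{equation}
For a level-$i$ cluster $C$, define
\[
 \lambda(C)=1+\eps\Bigl(H-\sum_{P}\xi_P\Bigr),\qquad \dem(C)=\lambda(C)\,\nu_t(C),
\]
where the sum runs over the ancestors of $C$ at levels above $i$. The multiplier $\lambda(C)$ is constant during the phase of $C$. By~\eqref{eq:xi} and Lemma~\ref{lem:weight}, it lies in $[1,1+\eps H]$. A cluster with only one child has the same demand as that child, so the definition is consistent with the gluing.

The remaining nodes of $\T_t$ are the internal, non-root nodes of local trees. For such a node $A$ of $\T_P$, set
\[
 \dem(A)=\bigl(\lambda(P)-\eps\xi_P\bigr)\nu_t(A)+\sum_{Q\subseteq A}\gamma_Q,
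\]
summing over the internal nodes $Q$ of $\T_P$ contained in $A$. The same formula holds for the leaves of $\T_P$.

\begin{lemma}[Demands]\label{lem:demands}
At every time, $\T_t$ is a demand tree whose root has demand $k+1/2$. Every node satisfies $\nu_t(A)\le\dem(A)\le\nu_t(A)+1/2$. While a local tree is kept, the demand of each of its nodes is a fixed affine function of that node's mass, with slope in $[1,2]$.
\end{lemma}
\begin{proof}
The root has demand $(1+\eps H)k=k+1/2$. At a non-root internal node of a local tree,~\eqref{eq:margin} holds with equality. At the root $Q$ of $\T_P$, with children $A$ and $A'$, inequality~\eqref{eq:xi} gives
\[
 \dem(Q)-\dem(A)-\dem(A')=\eps\xi_P\nu_t(P)-(\eps\omega_P-\gamma_Q)\ge\gamma_Q.
\]
The difference $\dem-\nu_t$ is nonnegative and superadditive, so it never exceeds its value $1/2$ at the root. The last claim follows from the definitions.
\end{proof}

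\section{Competitive Analysis}\label{sec:analysis}
The algorithm keeps all servers on sites and ends every step in a feasible configuration of $\T_t$. By Lemmas~\ref{lem:sites}(c) and~\ref{lem:demands}, it then has a server on every point holding $m$ particles, including the request.

Consider a step $t\ge1$ and write $j=j(t)$. The clusters and local trees at levels above $j$ survive. Inside each level-$(j+1)$ cluster, the whole subtree is replaced. The algorithm proceeds in two stages. It first \emph{rebuilds} the configuration inside each level-$(j+1)$ cluster, without changing the number of servers in that cluster. It then \emph{repairs} the remaining violations by Lemma~\ref{lem:repair}.

Rebuilding by repairs alone could be too expensive, because the old and new trees may order the same sites very differently. We use a matching instead.

\paragraph{Rebuilding.}
Fix a level-$(j+1)$ cluster $P$. We first compute an integral target on its new subtree. Working from the top down,~\eqref{eq:margin} gives a measure $\tilde\nu$ on $P\cap S_t$ with $\tilde\nu(P)=\dem(P)$ and $\tilde\nu(A)\ge\dem(A)$ at every node $A$. By Lemma~\ref{lem:demands}, $\tilde\nu-\nu_t$ is a nonnegative measure on these sites of total mass at most $1/2$. List the sites from left to right, and let $\zeta$ be the integral measure whose prefix sums are those of $\tilde\nu$ rounded down. Every node is an interval of the list, so
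\begin{equation}\label{eq:target}
 \zeta(P)=\lfloor\dem(P)\rfloor,\qquad \dem(A)-1<\zeta(A)<\nu_t(A)+\tfrac32.
\end{equation}
Create $\zeta(f)$ \emph{slots} at each site $f$, and let $\Lambda=\diam(P\cap S_t)$. Then do the following.
\begin{enumerate}
\item Find a minimum-cost partial matching between the servers in $P$ and the slots. A matched pair costs its distance, and an unmatched slot costs $\Lambda$. Move the matched servers to their slots.
\item Move every unmatched server whose site was retired to the successor of that site. By Lemma~\ref{lem:stable}(a), it stays in $P$.
\item Fill unmatched slots with unmatched servers until one of the two runs out.
\end{enumerate}
At time $0$, we apply the construction of $\zeta$ to the whole tree and move the servers to its $k$ slots. This configuration is feasible by~\eqref{eq:target}.

Let $L_P$ and $L'_P$ be the sums of $L(Q)$ over the internal nodes of the old and the new subtree of $P$. Note that $\Lambda\le L'_P$. Let $a_P$ be the mass whose anchors enter $P$ in this step. Let $\tau_P$ be the mass-weighted distance moved by the anchors that stay in $P$.

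\begin{lemma}[Rebuilding Cost]\label{lem:rebuild}
The moves in items 1 and 3 cost $O(L_P+(1+a_P)L'_P+\tau_P)$. After rebuilding, the internal nodes of the new subtree contribute at most $8(1+a_P)L'_P$ to $\Phi$.
\end{lemma}
\begin{proof}
Let $X$ be the counting measure of the servers in $P$ before the step. All measures in this proof are restricted to $P$, and $\alpha(g)$ denotes the integral of $g$ against $\alpha$.

The moves in items 1 and 3 cost at most the value of the matching. By linear programming duality, this value is the maximum of $\sum u_e-\sum v_x$, over numbers $u_e\le\Lambda$ for the slots and $v_x\ge0$ for the servers with $u_e-v_x\le d(e,x)$. Given an optimal dual solution, put $g(w)=\min\{\Lambda,\min_x(v_x+d(x,w))\}$. This function is $1$-Lipschitz, takes values in $[0,\Lambda]$, and satisfies $g(e)\ge u_e$ and $g(x)\le v_x$. So the value of the matching is at most $\zeta(g)-X(g)$.

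We use the following estimate. If two measures on the leaves of a subtree satisfy $\beta(A)-\alpha(A)\le\kappa$ at every node, where $\kappa\ge0$, then
\begin{equation}\label{eq:treebound}
 \beta(g)-\alpha(g)\le\kappa\Bigl(\Lambda+2\sum_QL(Q)\Bigr).
\end{equation}
To see this, let $g_A$ be the minimum of $g$ over $A$. On the leaves, $g$ equals $g_P$ plus the sum of $(g_A-g_Q)\mathbf 1_A$ over all nodes $A$ with parent $Q$. The coefficients satisfy $0\le g_P\le\Lambda$ and $0\le g_A-g_Q\le L(Q)$, which proves~\eqref{eq:treebound}.

The old configuration was feasible, so $\nu_{t-1}(A)-X(A)<1$ at every old node. Applying~\eqref{eq:treebound} to the old subtree, and to the new one with~\eqref{eq:target}, we get
\[
 \nu_{t-1}(g)-X(g)\le\Lambda+2L_P,\qquad \zeta(g)-\nu_t(g)\le\tfrac32(\Lambda+2L'_P).
\]
Also $\nu_t(g)-\nu_{t-1}(g)\le\tau_P+a_P\Lambda$, since $g\ge0$ and mass that leaves $P$ can only lower the left side. Adding the three bounds proves the first claim.

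The multiplier $\lambda(P)$ does not change in this step, so the demand of $P$ rises by at most $2a_P$. Old feasibility then gives $\zeta(P)<X(P)+1+2a_P$. Hence fewer than $1+2a_P$ slots remain empty. By~\eqref{eq:target}, every new node has slack greater than $-(1+2a_P)$ and penalty at most $2+2a_P$. Each internal node $Q$ has two children, whose penalties are weighted by $2L(Q)$. This proves the second claim.
\end{proof}

The next lemma is where the number of scales drops out of the analysis.

\begin{lemma}[Total Length]\label{lem:length}
The sum of $L(Q)$ over the internal nodes of all local trees ever built is $O(kHT+k\Delta)$.
\end{lemma}
\begin{proof}
A local tree $\T_P$ of level $i$ contributes $\ell_i\omega_P$. Suppose it is built at time $s$ and discarded at time $t$. Both times refresh level $i$, so $T_t-T_{s-1}\ge\ell_i$, where $T_{-1}=0$. Charge $\omega_P(T_u-T_{u-1})$ to each step $u\in[s,t]$. Every tree that charges step $u$ exists at time $u-1$ or at time $u$. By~\eqref{eq:total}, the total charge is at most $kHT/2$.

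The trees that are never discarded have fewer than $3k$ internal nodes in total. A level-$i$ tree separates two clusters, so $5D_i<\Delta$, and each of its nodes has $L(Q)\le2\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Call a particle \emph{crossing} in step $t$ if its anchor changes its level-$(j(t)+1)$ cluster. Let $i^*>j(t)$ be the highest level at which its cluster changes. By Lemma~\ref{lem:stable}(b), the particle is reassigned in this step and has traveled more than $8\ell_{i^*}$ since its previous reassignment. These stretches of travel are disjoint for different crossings of the same particle. Therefore
\begin{equation}\label{eq:cross}
 \frac1m\sum_{\text{crossings}}\ell_{i^*}\le T/8.
\end{equation}

We bound the increase of $\Phi$ in the surviving local trees. Their nodes are unions of level-$(j(t)+1)$ clusters. So rebuilding does not change their server counts, and only crossing particles change their masses. At each level $i$ with $j(t)<i\le i^*$, a crossing particle adds mass $1/m$ to $O(\log k)$ nodes. By Lemma~\ref{lem:demands}, adding this mass to a child of $Q$ raises $\Phi$ by at most
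\[
 2L(Q)\cdot\frac2{\gamma_Q}\cdot\frac2m=\frac{8\ell_i}{\eps m}.
\]
The $\ell_i$ form a geometric sequence, so the crossing raises $\Phi$ by $O(kH\log k)\,\ell_{i^*}/m$. By~\eqref{eq:cross}, these increases total $O(kH\log k)\,T$.

Discarding a local tree cannot raise $\Phi$. It remains to sum the bounds of Lemma~\ref{lem:rebuild} over all steps and clusters.
\begin{itemize}
\item The terms $L_P+L'_P$ total $O(kHT+k\Delta)$ by Lemma~\ref{lem:length}.
\item The terms $\tau_P$ total $O(kT+k\Delta)$ by Lemma~\ref{lem:anchor}.
\item All new local trees have level at most $j(t)$, so $L'_P\le kH\ell_{j(t)}$ by~\eqref{eq:total}. The mass $a_P$ consists of crossing particles. Hence the terms $a_PL'_P$ total $O(kHT)$ by~\eqref{eq:cross}.
\end{itemize}
The initial placement costs at most $k\Delta$. It is feasible, so the initial potential is $O(k\Delta)$. By Lemma~\ref{lem:repair} and $\Phi\ge0$, the repairs cost at most the initial potential plus all its increases. Thus all server moves other than successor moves have total length
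\[
 J=O(kH\log k)\,T+O(k\Delta).
\]
By~\eqref{eq:lip}, such a move raises the radius of a server's location by at most its length. Applying Lemma~\ref{lem:succ} to each server bounds the successor moves by $O(kT+J+k\Delta)$. Since $H=O(\log^3k)$, the total cost is $O(k\log^4k)\,T+O(k\Delta)$. Appendix~\ref{app:time} verifies the running time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:round} to the guide of Lemma~\ref{lem:guide}.
\end{proof}

\section{Conclusion and Discussion}
We have shown that a deterministic polynomial-time algorithm can come within a polylogarithmic factor of the optimal competitive ratio for $k$-server on every finite metric. The factor $\log n$ enters only through the tree embedding in the guide. Given a polynomial-time guide with $m=\poly(n)$ and ratio $\polylog k$, Theorem~\ref{thm:round} would immediately give ratio $k\polylog k$.

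We have not optimized the factor $\log^4k$ in the rounding. Two of its logarithms come from the depth of the local trees, and two from the telescoping sum in Lemma~\ref{lem:weight}. Reaching ratio $O(k)$ in polynomial time would need a different approach, since the guide itself loses a factor $\Omega(\log k)$ in the worst case. Our result also leaves open whether near-linear ratio is possible with time and memory $\poly(k)$, and it does not settle whether \Harmonic{} is $k(k+1)/2$-competitive.

\appendix
\section{Proof of Lemma~\ref{lem:count}}\label{app:count}
\begin{proof}
For $q\in\mathbb Z$, call $t$ a \emph{$q$-event} if $R_t\le9\theta_t$ and $2^q\le R_t<2^{q+1}$. Let $\ell$ be the smallest power of $4$ that is at least $2^q/576$. At every $q$-event $\ell_{j(t)}\ge\ell$, so $(T_{t-1},T_t]$ contains a multiple of $\ell$. Hence any three consecutive $q$-events $t_1<t_2<t_3$ satisfy $T_{t_3}-T_{t_1}\ge2^q/576$.

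Let $I_q=[2^{q-1},2^{q+2}]$. Let $U_q$ be the sum of $T_t-T_{t-1}$ over the times $t\in(a,b]$ with $R_t\in I_q$. Let $W_q$ be the total variation of the sequence obtained by projecting each $R_t$ onto $I_q$. If $R_t$ stays in $I_q$ throughout $(t_1,t_3]$, then this interval contributes at least $2^q/576$ to $U_q$. Otherwise it contributes at least $2^{q-1}$ to $W_q$.

The intervals from the first $q$-event to the third, from the third to the fifth, and so on, are disjoint. So there are at most $2+O((U_q+W_q)/2^q)$ many $q$-events, and they contribute $O(2^q+U_q+W_q)$ to the sum in the lemma. Every number lies in at most four of the intervals $I_q$. Hence $\sum_qU_q\le4(T_b-T_a)$ and $\sum_qW_q\le4W$. Finally, $q$-events exist only if $2^q\le\max_tR_t$, and these powers of two sum to at most $2\max_tR_t$.
\end{proof}

\section{Running Time}\label{app:time}
Every step we process advances the clock by at least $1/m$. So all levels with $\ell_i\le1/m$ are refreshed in every step, and if also $5D_i<1$, their clusters are single sites. Let $j_{\max}$ be the first level with $\ell_{j_{\max}}\ge\Delta$. At this level and above there is only one cluster. When $j(t)\ge j_{\max}$, every point is active and the step does not depend on the exact value of $j(t)$. It therefore suffices to store the clock modulo $\ell_{j_{\max}}$ and to maintain $O(\log(m\Delta))$ levels.

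For each of these levels we store the at most $3k$ sites present at the start of its phase, their clusters, and the local trees with their lengths and the numbers $\xi_P$. We also store the particles, anchors, and servers. Masses, radii, and the reduced clock are multiples of $1/m$ of polynomial bit length. Each $\xi_P$ is computed from distances and masses alone, and each demand is a sum of polynomially many such terms. So bit lengths do not grow over time.

A step computes the radii, performs one greedy scan, and builds the refreshed clusters and spanning trees. It then solves at most $3k$ matching problems of size $O(k)$ and makes $O(k^2)$ repair moves. All of this takes time $\poly(n,m,\log\Delta)$.

\end{document}
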